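\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\title{Projections of the natural measure for Kleinian limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\maketitle

\begin{abstract}
Let $\Gamma$ be a convex cocompact Kleinian group with algebraic entries
whose limit set has dimension $\delta>1$. We prove that every orthogonal
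projection of the natural measure on the limit set has a H\"older
continuous density, provided that the exponents of the Fuchsian subgroups
of $\Gamma$ stay below $\delta-1$. The same holds for all smooth nonlinear
projections, and for these the threshold $\delta-1$ is sharp. We also
determine the largest dimension in which a circle can meet the limit set.
\end{abstract}

\section{Introduction}

The limit set of a convex cocompact Kleinian group is a deterministic
planar fractal generated by finitely many M\"obius maps. Schottky Cantor
sets are the simplest examples. Such a set carries a natural measure, the
Patterson--Sullivan measure, which is a multiple of Hausdorff measure
\cite{Su}. We ask whether this measure behaves under projections as well as
the natural measure of a percolation fractal does.

Marstrand's theorem \cite{M} describes almost every projection of a planar
set. For percolation fractals of dimension greater than 1 much more is
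true. Almost surely every projection contains an interval \cite{RS}, and
every projection of the natural measure, apart from the two along the axes,
has a H\"older continuous density \cite{PR}; see \cite{SS} for other random
measures. The proofs depend on the independent randomness present in every
small square.

For deterministic fractals with enough rotation, the dimension of every
projection is known \cite{HS}. Absolute continuity in every direction can
fail for planar self-similar measures \cite{R1}, although it holds for
typical parameters \cite{R2}. Further results on self-similar measures,
including smoothness of projections in dimensions three and higher under a
spectral gap condition, are in \cite{ARW1,JS}. The closest result to ours
is due to Algom, Rodriguez Hertz and Wang \cite{ARW2}: every projection of
a nonlinear analytic self-conformal measure of dimension greater than 1 is
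absolutely continuous. Their estimates are in $L^1$. They do not control
the mass near an individual line, and so do not give bounded densities or
intervals in the projections.

We show that the conclusion of \cite{PR} holds, with no randomness and no
exceptional direction, for a large class of limit sets. The class contains
Cantor sets of dimension arbitrarily close to 1. For groups with algebraic
entries we find that the only obstruction is a circle preserved by a large
subgroup. Along the way we prove, for circles and limit sets, an analogue
of the slicing theorem of Shmerkin \cite{Sh} and Wu \cite{W}.

In place of independence we use the dynamics of $\Gamma$ on the space of
circles, whose topological side was studied in \cite{MMO}. Our plan has
three steps: a closing lemma, a dimension increment from a projection
theorem, and an $L^2$ estimate. It comes from work on effective
equidistribution in spaces of finite volume \cite{BFLM,LM,LMW}, and the
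form of the increment is modelled on the multislicing method of B\'enard
and He \cite{BH}. In our setting most of a circle misses the limit set, and
the size of the part that remains is itself unknown. We deal with this by
following only circles on which that part is as large as possible. For
them, the entropy created by branching cancels the entropy lost when two
branches merge.

\section{Notation and results}

Throughout, $\Gamma<\mathrm{PSL}_2(\C)$ is a non-elementary convex
cocompact group: it is discrete, and acts cocompactly on the convex hull in
$\mathbb H^3$ of its limit set $\Lambda$. We assume $\infty\notin\Lambda$
and put $\delta=\dim_H\Lambda$. The {\it natural measure} $\mu$ is the
$\delta$-dimensional Hausdorff measure on $\Lambda$. By \cite{Su},
$\mu(B(z,r))\asymp r^\delta$ for $z\in\Lambda$ and $0<r<1$.

Fix $o\in\mathbb H^3$ and write $|\gamma|=d(o,\gamma o)$. The {\it
exponent} of a subgroup $\Delta$ is
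\[
\delta(\Delta)=\limsup_{v\to\infty}\frac1v\log
\#\{\gamma\in\Delta:|\gamma|\le v\},
\]
and $\delta(\Gamma)=\delta$. Counting lines as circles, we define
\[
\tau=\sup\{\delta(\Delta):\Delta<\Gamma\text{ preserves a circle}\}\ge0 .
\]
We call $\Gamma$ {\it algebraic} if it is conjugate to a subgroup of
$\mathrm{PSL}_2(\overline\Q)$. Let
$\pi_\theta(x+iy)=x\cos\theta+y\sin\theta$, and denote the image of a
measure $\nu$ under $F$ by $F_*\nu$.

\begin{thm}\label{thm:main}
Let $\Gamma$ be algebraic and $\tau<\delta-1$. There is $\alpha>0$ such
that $(\pi_\theta)_*\mu$ has a density $y^\theta$ for every $\theta$, and
$(\theta,t)\mapsto y^\theta(t)$ is $\alpha$-H\"older continuous.

More generally, let $\phi$ be a compactly supported Lipschitz function, and
let $F$ be a real $C^2$ function without critical points on a neighbourhood
of $\supp\phi$. Then $F_*(\phi\mu)$ has an $\alpha$-H\"older continuous
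density.
\end{thm}

In particular every orthogonal projection of $\Lambda$ contains an
interval. So do its radial projection from any point and its set of
distances to any point.

\begin{thm}\label{thm:slice}
Let $\Gamma$ be algebraic. For every compact regular $C^2$ arc $\Sigma$,
the upper box dimension of $\Lambda\cap\Sigma$ is at most
$\max(\delta-1,\tau)$. Moreover,
\[
\sup_{C\text{ a circle}}\dim_H(\Lambda\cap C)=\max(\delta-1,\tau).
\]
\end{thm}

\begin{rem}
If $\tau>\delta-1$, some circle $C$ has $\dim_H(\Lambda\cap C)>\delta-1$.
The measure of its $r$-neighbourhood is then much larger than $r$, and a
function with $C$ as a level set does not send $\mu$ to a measure with
bounded density. Thus the condition in Theorem \ref{thm:main} is sharp,
except for the case $\tau=\delta-1$, which we leave open. Algebraicity is
used only in Lemma \ref{lem:closing}; we do not know whether it can be
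dropped.
\end{rem}

The hypotheses are satisfied by many groups.

\begin{prop}\label{prop:ex}
Algebraic groups with $\tau=0$ are dense among Schottky groups.
\end{prop}

\begin{proof}
Let $k=\Q(2^{1/3}e^{2\pi i/3})$, so that $k\cap\R=\Q$, and let $\sigma$ be
the real embedding of $k$. Under $(\mathrm{id},\sigma)$ the field $k$ is
dense in $\C\times\R$. Since $\mathrm{SL}_2$ is generated by elementary
matrices, $\mathrm{SL}_2(k)$ is dense in
$\mathrm{SL}_2(\C)\times\mathrm{SL}_2(\R)$.

Take Schottky generators $g_1,\dots,g_r$ with $\|g_j^{\pm1}\|<M$. Let
$h_1,\dots,h_r$ be high powers of real Schottky generators. By ping-pong,
every cyclically reduced word of length $\ell\ge1$ in the $h_j$, or in any
nearby tuple, has trace larger than $2M^\ell$ in modulus. Approximating the
pairs $(g_j,h_j)$ in $\mathrm{SL}_2(k)$, we get a Schottky group in which
$|\sigma(\tr\gamma)|>|\tr\gamma|$ for all $\gamma\ne1$. These traces are
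not rational, hence not real. An element preserving a disc has real trace,
so $\tau=0$.
\end{proof}

The dimension $\delta$ is continuous on the connected space of Schottky
groups of a given rank \cite{AR}, and for suitable ranks it takes values on
both sides of 1 \cite{A}. Theorem \ref{thm:main} therefore applies to
Cantor sets with $\delta-1$ arbitrarily small.

Section 3 contains the counting estimates for circles. In Section 4 we show
that the magnifications of a circle with a large intersection spread out in
the space of circles. Theorem \ref{thm:slice} follows in Section 5.
Section 6 treats projections whose fibres are circles, and Section 7 the
general case.

\section{Counting estimates for circles}

A conformal change of coordinates multiplies $\mu$ by a smooth positive
function and does not affect our statements. We therefore work on the unit
sphere $S^2\subset\R^3$, with the spherical Hausdorff measure. We use the
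form $\la x,y\ra=-x_0y_0+x_1y_1+x_2y_2+x_3y_3$ on $\R^4$, the hyperboloid
model with $o=(1,0,0,0)$, and the null vectors $\xi(z)=(1,z)$, $z\in S^2$.
From now on $\Gamma$ is a subgroup of $\mathrm{SO}^+(3,1)$ with algebraic
entries. Euclidean norms are denoted $|\cdot|$.

A vector $w$ with $\la w,w\ra=1$ defines the circle
$C_w=\{z:\la w,\xi(z)\ra=0\}$. In coordinates,
\begin{equation}\label{coord}
w=\frac{(b,\omega)}{\sqrt{1-b^2}},\qquad
\la w,\xi(z)\ra=\frac{\omega\cdot z-b}{\sqrt{1-b^2}},\qquad
\omega\in S^2,\ |b|<1.
\end{equation}
Let $\cC_A$ be the set of such $w$ with $|\la w,o\ra|\le A$. It is a
compact part of a three-dimensional quadric, and for $w\in\cC_A$ we have
$|\la w,\xi(z)\ra|\asymp\dist(z,C_w)$. Implicit constants may depend on
$\Gamma$ and $A$. We write $A'$ for a constant depending only on these,
which may increase from line to line.

Let $z_\gamma\in S^2$ be the direction of $\gamma o$ seen from $o$. Then
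\begin{equation}\label{orbit}
\gamma o=\sinh|\gamma|\;\xi(z_\gamma)+e^{-|\gamma|}o .
\end{equation}
We use the following standard consequences of convex cocompactness; see
\cite{Su}. There is $R$ such that the segments $[o,\gamma o]$ and the rays
from $o$ to $\Lambda$ stay within distance $R$ of $\Gamma o$. The group is
hyperbolic, $|\gamma|+1$ is comparable to one plus the word length, and
$\#\{\gamma:|\gamma|\le v\}\lesssim e^{\delta v}$. Put
$\Gamma_v=\{\gamma:||\gamma|-v|\le R\}$. There is $R_1$ such that, for
large $v$, the balls
\[
B_\gamma=B(z_\gamma,R_1e^{-v}),\qquad\gamma\in\Gamma_v,
\]
cover $\Lambda$ even when their radii are halved, and every ball of radius
$e^{-v}$ meets $O(1)$ of them.

The objects we count are
\[
\cP_v^A(w)=\{\gamma\in\Gamma:||\gamma|-v|\le A,\ |\la w,\gamma o\ra|\le A\},
\qquad N_A(v)=\sup_{w\in\cC_A}\#\cP_v^A(w).
\]
By \eqref{orbit}, and up to changing $A$, the condition on
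$\la w,\gamma o\ra$ says that $z_\gamma$ is within $O(e^{-v})$ of $C_w$. It
also says that the magnified circle $\gamma^{-1}w$ belongs to $\cC_A$.

Let $w_0\in\cC_A$ and $\gamma\in\cP_n^A(w_0)$. For $0<i<n$ choose
$\gamma_i\in\Gamma$ with $\gamma_io$ within $R$ of the point of
$[o,\gamma o]$ at distance $\min(i,|\gamma|)$ from $o$. Put $\gamma_0=1$,
$\gamma_n=\gamma$ and
\[
w_i=\gamma_i^{-1}w_0 .
\]
We call $w_i$ the {\it state} of $\gamma$ at time $i$.

\begin{lem}\label{lem:count}
\begin{itemize}
\item[i)] For $i\le j$ we have $w_i\in\cC_{A'}$ and
$\gamma_i^{-1}\gamma_j\in\cP_{j-i}^{A'}(w_i)$.
\item[ii)] Let $w\in\cC_A$ and $0\le u\le v$. A ball of radius $e^{-u}$
contains $z_\gamma$ for $O(N_{A'}(v-u))$ elements $\gamma\in\cP_v^A(w)$.
\item[iii)] The number $\beta=\limsup_{v\to\infty}v^{-1}\log N_A(v)$ is the
same for all large $A$, and $\beta\ge\max(\delta-1,0)$.
\end{itemize}
\end{lem}

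\begin{proof}
Let $c$ parametrize $[o,\gamma o]$ by length. The function
$f(s)=\la w_0,c(s)\ra$ satisfies $f''=f$, hence
\[
|f(s)|\le A(e^{-s}+e^{s-|\gamma|}).
\]
Since $\la w_0,x\ra$ is the hyperbolic sine of the signed distance from $x$
to a plane, this gives i). In ii), the elements in question have $O(1)$
possible values of $\gamma_u$, and i) applies to $\gamma_u^{-1}\gamma$.

For iii) let $s_0=A+\log A$, with $n$ large. Then $|f|\le2$ at $s_0$ and at
$n-s_0$. So $w_{s_0}\in\cC_{A_0}$ and
$\gamma_{s_0}^{-1}\gamma_{n-s_0}\in\cP^{A_0}_{n-2s_0}(w_{s_0})$, where
$A_0$ depends only on $R$. There are $O(1)$ choices for $\gamma_{s_0}$ and
for $\gamma_{n-s_0}^{-1}\gamma$. Therefore
$N_A(n)\lesssim N_{A_0}(n-2s_0)$.

Finally, $S^2$ is covered by the $e^{-v}$-neighbourhoods of $O(e^v)$ great
circles, while $\#\Gamma_v\gtrsim e^{\delta v}$. This gives
$N_A(v)\gtrsim e^{(\delta-1)v}$ and $N_A(v)\ge1$ for large $A$ and $v$.
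\end{proof}

We will often use iii) in the form
\begin{equation}\label{beta}
N_A(v)\le e^{\beta v+o(n)}\qquad(0\le v\le n,\ n\to\infty).
\end{equation}

A {\it cell of scale $m$} is a dyadic cube of side
$2^{-\lfloor m/\log2\rfloor}\asymp e^{-m}$, and $[x]_m$ is the cell
containing $x$. If $w,\tilde w\in\cC_A$ lie in one cell of scale $m\ge v$,
then
\begin{equation}\label{stable}
\cP_v^A(w)\subset\cP_v^{A'}(\tilde w).
\end{equation}

The next lemma bounds how many magnifications of a circle can nearly
coincide.

\begin{lem}\label{lem:closing}
There is $L\ge1$, depending only on $\Gamma$, with the following property.
For every $A$, every $w\in\cC_A$ and every cell $Q$ of scale $Lv$,
\[
\#\{\gamma\in\cP_v^A(w):\gamma^{-1}w\in Q\}\le e^{\tau v+o(v)},
\]
uniformly in $w$ and $Q$.
\end{lem}

\begin{proof}
Call this set $\mathcal F$. Every $h\in\mathcal F\mathcal F^{-1}$ satisfies
$|h|\le2v+2A$ and $|hw-w|\lesssim e^{(1-L)v}$.

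Suppose that these $h$ have no common nonzero fixed vector. Then we can
choose four independent rows from the matrices $h-I$. Their entries lie in
a fixed number field, and the denominators and all the conjugates of the
entries are at most $e^{C(v+A)}$, with $C=C(\Gamma)$. Taking the norm of the
determinant, we see that its modulus is at least $e^{-C'(v+A)}$. Cramer's
rule gives $|w|\lesssim e^{(C''+1-L)v}$ with $C''=C''(\Gamma)$. As
$|w|\ge1$, this is impossible for $L>C''+1$ and large $v$.

So $\mathcal F\mathcal F^{-1}$ lies in the stabilizer $\Delta$ of a nonzero
vector. If the vector is spacelike then $\Delta$ preserves a circle.
Otherwise $\Delta$ is finite, because $\Gamma$ has no parabolic elements.
In both cases $\delta(\Delta)\le\tau$.

Hyperbolic groups satisfy Haagerup's inequality \cite{Ha}: if $f$ is
supported on $\{|\gamma|\le v+A\}$, then
$\|f*f'\|_2\le p(v)\|f\|_2\|f'\|_2$ for all $f'\in\ell^2(\Gamma)$, with $p$
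a polynomial. Let $\nu$ and $\check\nu$ be the uniform probability measures
on $\mathcal F$ and $\mathcal F^{-1}$. The probability measure
$(\nu*\check\nu)^{*k}$ has $\ell^2$ norm at most
$(p(v)^2/\#\mathcal F)^k$. Its support therefore has at least
$(\#\mathcal F/p(v)^2)^{2k}$ elements, all lying in $\Delta$ and satisfying
$|\gamma|\le2k(v+A)$. Letting $k\to\infty$ we get
$\#\mathcal F\le p(v)^2e^{\tau(v+A)}$.
\end{proof}

\section{Entropy estimates for the magnified circle}

In this section we assume $\beta>\tau$; in particular $\beta>0$.

A {\it rich sequence} consists of a constant $A$ and, for a sequence of
numbers $n\to\infty$, of vectors $w_0\in\cC_A$ and sets
$X\subset\cP_n^A(w_0)$, both depending on $n$, such that
\[
\log\#X=\beta n-o(n).
\]
Rich sequences exist by the definition of $\beta$. Subsets of relative size
$e^{-o(n)}$ again form a rich sequence. Below, all times and scales are
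fixed positive multiples of $n$. By Lemma \ref{lem:count} i) and
\eqref{beta}, the sets $\{\gamma_i:\gamma\in X\}$ form a rich sequence as
well, with $i$ in place of $n$.

Let $\mathcal N(X,m)$ be the number of cells of scale $m$ that meet
$\{\gamma^{-1}w_0:\gamma\in X\}$. For $0<\eta\le1$ define
\[
D(\eta)=\inf\ \liminf_{n\to\infty}\frac{\log\mathcal N(X,an)}{an},
\]
where the infimum is over all rich sequences and all $0<a\le\eta$. As
$\eta$ decreases to 0, $D(\eta)$ increases to a limit $D\le3$. The aim of
the section is the following.

\begin{prop}\label{prop:full}
If $\beta>\tau$ then $D=3$.
\end{prop}

Fix a rich sequence and choose $\gamma\in X$ uniformly at random. Given
times $i$ and $i+v\le n$, we write
\[
w=w_i,\qquad g=\gamma_i^{-1}\gamma_{i+v},\qquad w'=w_{i+v}=g^{-1}w .
\]
We denote Shannon entropy by $H$.

\begin{lem}\label{lem:balance}
We have $H(g|w)\ge H(g|\gamma_i)\ge\beta v-o(n)$. If $m\ge v$, then both
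$H(g|[w]_m)$ and $H(g|[w']_m)$ are at most $\beta v+o(n)$.
\end{lem}

\begin{proof}
The state $w$ is a function of $\gamma_i$, and
\[
\beta n-o(n)=H(\gamma)\le H(\gamma_i)+H(g|\gamma_i)+H(\gamma|\gamma_{i+v}).
\]
By Lemma \ref{lem:count} i) and \eqref{beta}, the first and last terms on
the right add up to at most $\beta(n-v)+o(n)$. For the upper bounds, note
that $g\in\cP_v^{A'}(w)$ and $g^{-1}\in\cP_v^{A'}(w')$, and use
\eqref{stable} and \eqref{beta}.
\end{proof}

Let $P_g$ be the Euclidean orthogonal projection of $\R^4$ with kernel
$\R\xi(z_g)$, and let $\ell_g(y)=\la y,\xi(z_g)\ra$. The map $g^{-1}$ is a
boost followed by a rotation. The boost multiplies $\xi(z_g)$ by
$e^{-|g|}$, multiplies $\xi(-z_g)$ by $e^{|g|}$, and fixes the plane
orthogonal to both. Hence
\begin{equation}\label{box}
|g^{-1}y|\asymp e^{-v}|y|+|P_gy|+e^v|\ell_g(y)|\qquad(y\in\R^4).
\end{equation}

\begin{lem}\label{lem:step}
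Let $m\ge2v$ and put
\[
E_1=H([\ell_g(w)]_{m+v}\,|\,g,[w]_m),\qquad
E_2=H([P_gw]_m\,|\,g,[w]_{m-v}).
\]
Then
\begin{align}
H([w']_m)&\ge H([w]_{m-v})+E_2+E_1-o(n),\label{step}\\
E_1&\ge\tfrac13H([w]_{m+v}|[w]_m)-o(n),\label{E1}\\
E_2&\ge\tfrac23H([w]_m|[w]_{m-v})-o(n).\label{E2}
\end{align}
\end{lem}

\begin{proof}
By \eqref{box}, the pair $(g,[w']_m)$ determines $[w]_{m-v}$, $[P_gw]_m$
and $[\ell_g(w)]_{m+v}$ up to $O(1)$ possibilities. Also $(g,[w]_m)$
determines the first two of these up to $O(1)$ possibilities. The chain
rule gives
\[
H([w']_m)+H(g|[w']_m)\ge H([w]_{m-v})+H(g|[w]_{m-v})+E_2+E_1-O(1).
\]
By Lemma \ref{lem:balance}, the conditional entropy of $g$ on the left is
at most $\beta v+o(n)$, and the one on the right is at least
$\beta v-o(n)$. This proves \eqref{step}.

For the other two inequalities let $m'$ be $m$ or $m-v$, so that $m'\ge v$,
and put $Q=[w]_{m'}$. Let $G=(g_1,g_2,g_3)$ consist of three copies of $g$
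that are conditionally independent given $w$. Lemma \ref{lem:balance} gives
$H(G|Q)-H(G|w)\le o(n)$, so
\begin{equation}\label{indep}
H([w]_{m'+v}|Q,G)\ge H([w]_{m'+v}|Q)-o(n).
\end{equation}

Write $z_j=z_{g_j}$ and $\xi_j=\xi(z_j)$. Let $s$ be the least distance
between two of the $z_j$, and put $u=\min(v,\log^+(1/s))$. We claim that
$\mathbb Eu=o(n)$. Let $u_{12}$ be the integer part of the same quantity
for the pair $z_1,z_2$. It takes at most $v+1$ values, so Lemma
\ref{lem:count} ii) gives
\[
\beta v-o(n)\le H(g_2|w,g_1)\le\log(v+1)+\beta(v-\mathbb Eu_{12})+o(n).
\]
As $\beta>0$, the claim follows by symmetry.

Now fix the values of $Q$ and $G$, and let $H'$ denote entropy for the
conditional law. We show that
\begin{equation}\label{three}
\begin{split}
\sum_{j=1}^3H'([\ell_{g_j}(w)]_{m'+v})&\ge H'([w]_{m'+v})-O(1+u),\\
\sum_{j=1}^3H'([P_{g_j}w]_{m'+v})&\ge2H'([w]_{m'+v})-O(1+u).
\end{split}
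\end{equation}
Since $H'([w]_{m'+v})=O(1+v)$, we may assume $s\ge Ce^{-v/3}$ for a large
constant $C$. Fix a state $w_Q\in Q$. We have
$\la w_Q,\xi_j\ra=O(e^{-v})$ and $\la\xi_j,\xi_l\ra=-|z_j-z_l|^2/2$. The
Gram determinant of $w_Q,\xi_1,\xi_2,\xi_3$ is therefore
\[
-\tfrac14\prod_{j<l}|z_j-z_l|^2+O(e^{-2v}),
\]
and these vectors form a basis with $|\det|\gtrsim s^3$. Moreover, $w$ and
$w_Q$ lie on the same quadric, so
\begin{equation}\label{tangent}
\la w-w_Q,w_Q\ra=-\tfrac12\la w-w_Q,w-w_Q\ra=O(e^{-m'-v}).
\end{equation}
Thus the three numbers $\ell_{g_j}(w)$, known to precision $e^{-m'-v}$,
determine $w$ to precision $O(s^{-3}e^{-m'-v})$. This gives the first line
of \eqref{three}.

For the second line write $w-w_Q=a_0w_Q+\sum_ja_j\xi_j$. Then
$a_j=O(s^{-3}e^{-m'})$, and \eqref{tangent} gives
$a_0=O(s^{-3}e^{-m'-v})$. Discretize everything at scale $m'+v$. Up to
$O(s^{-O(1)})$ possibilities, $(a_1,a_2,a_3)$ determines $w$, and
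$P_{g_j}w$ determines the two coordinates $a_l$ with $l\in\{1,2,3\}$,
$l\ne j$. So the second line follows from Shearer's inequality
\[
2H'(a_1,a_2,a_3)\le H'(a_1,a_2)+H'(a_1,a_3)+H'(a_2,a_3).
\]

Finally, average \eqref{three} over $(Q,G)$ and use \eqref{indep}. Each
term on the left can only increase if we condition on $(Q,g_j)$ instead of
$(Q,G)$, and $(w,g_j)$ has the law of $(w,g)$. With $m'=m$ we obtain
\eqref{E1}, and with $m'=m-v$ we obtain \eqref{E2}.
\end{proof}

Together the three inequalities give, for $m\ge2v$,
\begin{equation}\label{heat}
H([w_{i+v}]_m)\ge\tfrac13\big(H([w_i]_{m-v})+H([w_i]_m)+H([w_i]_{m+v})\big)
-o(n).
\end{equation}
To gain over \eqref{heat} we need Bourgain's discretized projection theorem
\cite{B}, in the following form, which is a case of \cite[Theorem 1]{He}.
Here $\mathcal N_\rho$ is the covering number by balls of radius $\rho$.

\begin{thm}\label{thm:he}
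Given $0<d<3$ and $\kappa>0$ there is $\epsilon>0$ such that the following
holds for all small $\rho$. Let $S$ be a subset of the unit ball of $\R^3$
and $\nu$ a probability measure on unit vectors. Suppose that
$\mathcal N_\rho(S)\ge\rho^{-d+\epsilon}$ and that, for all $r\ge\rho$, all
$x$ and all unit vectors $y$,
\[
\mathcal N_\rho(S\cap B(x,r))\le\rho^{-\epsilon}r^\kappa\mathcal N_\rho(S),
\qquad
\nu\{\omega:|\omega\cdot y|\le r\}\le\rho^{-\epsilon}r^\kappa .
\]
Then, outside a set of $\omega$ of $\nu$-measure at most $\rho^\epsilon$,
every $S'\subset S$ with
$\mathcal N_\rho(S')\ge\rho^\epsilon\mathcal N_\rho(S)$ satisfies
$\mathcal N_\rho(\omega\cdot S')\ge\rho^{-d/3-\epsilon}$.
\end{thm}

\begin{proof}[Proof of Proposition \ref{prop:full}]
We first check that $D>0$. Take $m\le n$, $v=m/L$ and $i=n-v$. Lemmas
\ref{lem:balance} and \ref{lem:closing} give
\[
\log\mathcal N(X,m)\ge H([w']_m|\gamma_i)
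=H(g|\gamma_i)-H(g|\gamma_i,[w']_m)\ge(\beta-\tau)v-o(n).
\]
Hence $D\ge(\beta-\tau)/L>0$.

Suppose now that $D<3$. Let $\epsilon$ be given by Theorem \ref{thm:he} for
$d=D$ and $\kappa=\min(D,\beta/2)$. Fix an integer $J>6/\epsilon$, put
$\theta=\epsilon/(25\cdot3^J)$, and choose $\eta\le1/2$ with
$D(2\eta)\ge D-\theta$. Since $D(\eta)\le D$, there are a rich sequence $X$
and a scale $m=an$, $a\le\eta$, such that
\begin{equation}\label{extremal}
\log\mathcal N(X,m)\le(D+\theta)m .
\end{equation}
Put $v=m/3$, $i=n-v$ and $m_j=m+jv/J$ for $|j|\le J$. We will show that the
states at time $i$ have dimension close to $D$ at all the scales $m_j$, and
then use Theorem \ref{thm:he} to contradict \eqref{extremal}.

\medskip
{\it Step 1: the states at time $i$.} For $\gamma\in X$ let $p_j(\gamma)$
be the proportion of elements of $X$ with the same value of $[w_i]_{m_j}$
as $\gamma$. By pigeonholing there are numbers $h_j$ and a subset
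$Y\subset X$, of relative size at least $n^{-O(J)}$, on which
$e^{-h_j-1}\le p_j\le e^{-h_j}$ for all $j$. This has two consequences.
\begin{itemize}
\item[a)] The states of $Y$ at time $i$ meet at most $e^{h_j+1}$ cells of
scale $m_j$. Inside any cell of scale $m_j$ they meet at most
$e^{h_J-h_j+1}$ cells of scale $m_J$.
\item[b)] For the uniform measure on $Y$, or on any subset of relative size
$e^{-o(n)}$, we have $H([w_i]_{m_j})=h_j+o(n)$.
\end{itemize}
From now on $\gamma$ is uniform on $Y$. The sets
$\{\gamma_i:\gamma\in Y\}$ form a rich sequence and $m_j\le2\eta i$, so a)
gives
\begin{equation}\label{lower}
h_j\ge(D-\theta)m_j-o(n).
\end{equation}
Apply \eqref{heat} $J$ times with time step $v/J$. Together with b) and
\eqref{extremal} this gives
\[
(D+\theta)m\ge\sum_{|j|\le J}q_jh_j-o(n),
\]
where $q_j\ge3^{-J}$, $\sum q_j=1$ and $\sum q_jm_j=m$. Comparing with
\eqref{lower}, we find $h_j\le(D-\theta)m_j+2\cdot3^J\theta m+o(n)$. Thus,
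for large $n$,
\begin{equation}\label{linear}
|h_j-Dm_j|\le\epsilon v/4\qquad(|j|\le J).
\end{equation}

\medskip
{\it Step 2: the gain.} We claim that $E_1\ge(D+\epsilon)v/3$ for large
$n$. Suppose that this fails along a subsequence. Let $Z\subset Y$ be the
event that the conditional probability of the observed value of
$[\ell_g(w)]_{m+v}$, given $(g,[w]_m)$, is at least
$e^{-(D+2\epsilon)v/3}$. By Markov's inequality,
$\#Z\ge\epsilon(D+2\epsilon)^{-1}\#Y$. For fixed $(g,[w]_m)$, the variable
$[\ell_g(w)]_{m+v}$ takes at most $e^{(D+2\epsilon)v/3}$ values on $Z$.

For the uniform measure on $Z$, property b) and Lemma \ref{lem:balance}
give
\[
H(g,[w]_{m+v}\,|\,[w]_m)\ge\beta v+h_J-h_0-o(n).
\]
So there is a cell $Q$ of scale $m$ for which at least
$e^{\beta v+h_J-h_0-o(n)}$ pairs $(g,[w]_{m+v})$ occur on
$Z\cap\{w\in Q\}$. Let $\cG$ and $\mathcal Q$ be the sets of first and
second coordinates of these pairs. By \eqref{stable}, \eqref{beta} and a),
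$\#\cG\le e^{\beta v+o(n)}$ and $\#\mathcal Q\le e^{h_J-h_0+1}$. Hence both
bounds are attained up to factors $e^{o(n)}$, and the pairs fill a
proportion $e^{-o(n)}$ of $\cG\times\mathcal Q$.

Fix a state $w_Q\in Q$, and a state $w_q\in q$ for each $q\in\mathcal Q$.
Let $V=\{y:\la y,w_Q\ra=0\}$, a three-dimensional Euclidean subspace of
$\R^4$, and let $\rho=e^{-v}$. By \eqref{tangent}, $e^m(w_q-w_Q)$ is within
$O(\rho)$ of a point $y_q\in V$. Let $S$ be the set of the $y_q$, scaled by
a constant to lie in the unit ball. Up to constant factors, covering
numbers of subsets of $S$ at scale $\rho$ count the corresponding cells
$q$. By \eqref{linear}, $\mathcal N_\rho(S)\ge\rho^{-D+\epsilon}$. If
$0\le j<J$ and $e^{-(j+1)v/J}\le r\le e^{-jv/J}$, then a) and
\eqref{linear} give
\[
\frac{\mathcal N_\rho(S\cap B(x,r))}{\mathcal N_\rho(S)}
\le e^{h_0-h_j+o(n)}\le r^D\rho^{-3/J-\epsilon/2-o(1)}
\le\rho^{-\epsilon}r^\kappa .
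\]

For $g\in\cG$ the point $z_g$ is within $O(\rho)$ of the circle $C_{w_Q}$.
The form $\la\cdot,\cdot\ra$ is nondegenerate on $V$, and $V$ is spanned by
the vectors $\xi(z)$ with $z\in C_{w_Q}$; both statements hold uniformly
for $w_Q\in\cC_{A'}$. Hence the restriction of $\ell_g$ to $V$ is
$y\mapsto\lambda_g\,\omega_g\cdot y$, with $\omega_g\in V$ a unit vector
and $\lambda_g\asymp1$. Let $\nu$ be the law of $\omega_g$ for $g$ uniform
on $\cG$.

For a unit vector $y\in V$, the function $z\mapsto\la y,\xi(z)\ra$ on
$C_{w_Q}$ is a trigonometric polynomial of degree at most one and of norm
$\asymp1$. So for $\rho\le r\le1$, the points $z_g$ with
$|\omega_g\cdot y|\le r$ lie in two balls of radius $O(\sqrt r)$. By Lemma
\ref{lem:count} ii),
\[
\nu\{\omega:|\omega\cdot y|\le r\}\le e^{o(n)}r^{\beta/2}
\le\rho^{-\epsilon}r^\kappa .
\]

All hypotheses of Theorem \ref{thm:he} are satisfied. However, for a
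proportion $e^{-o(n)}=\rho^{o(1)}$ of the $g\in\cG$, the cells paired with
$g$ give a set $S_g\subset S$ with
$\mathcal N_\rho(S_g)\ge\rho^{o(1)}\mathcal N_\rho(S)$. By the definition of
$Z$,
\[
\mathcal N_\rho(\omega_g\cdot S_g)\lesssim\rho^{-D/3-2\epsilon/3}.
\]
This contradicts Theorem \ref{thm:he} and proves the claim.

\medskip
{\it Step 3: conclusion.} Insert the claim and \eqref{E2} in \eqref{step},
and use b) and \eqref{lower}:
\[
\log\mathcal N(X,m)\ge\tfrac13h_{-J}+\tfrac23h_0+\tfrac13(D+\epsilon)v-o(n)
\ge(D-\theta+\epsilon/9)m-o(n).
\]
As $2\theta<\epsilon/9$, this contradicts \eqref{extremal}.
\end{proof}

\section{Intersections with curves}

\begin{prop}\label{prop:beta}
We have $\beta\le\max(\delta-1,\tau)$.
\end{prop}

\begin{proof}
Suppose not. Then Proposition \ref{prop:full} applies, and
$\epsilon=(\beta-\delta+1)/2$ is positive. Choose $\eta$ with
$D(\eta)>3-\epsilon$. Take a rich sequence $X$ and write $n=i+v$ with
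$v=\eta i$. Call $w\in\cC_{A'}$ {\it crowded} if
\[
\#\cP_v^{A'}(w)\ge e^{(\beta-\epsilon)v}=e^{(\delta-1+\epsilon)v}.
\]
At most $e^{\beta n-\epsilon v+o(n)}$ elements of $X$ have a state $w_i$
that is not crowded, and we discard them. The remaining $\gamma_i$ form a
rich sequence all of whose final states are crowded.

There are $O(e^{\delta v})$ elements $g$ with $||g|-v|\le A'$. For each of
them, the condition $g\in\cP_v^{A'}(w)$ forces
$b=\omega\cdot z_g+O(e^{-v})$ in the coordinates \eqref{coord}, and so
confines $w$ to $O(e^{2v})$ cells of scale $v$. The crowded vectors
therefore meet
\[
O\big(e^{(\delta+2)v}e^{-(\delta-1+\epsilon)v}\big)=O(e^{(3-\epsilon)v})
\]
cells of scale $v$. This contradicts $D(\eta)>3-\epsilon$.
\end{proof}

\begin{lem}\label{lem:curve}
Let $F$ be a $C^2$ function without critical points on a neighbourhood of a
compact set $K\subset S^2$. For every $\epsilon>0$, all $t$ and all
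$0<r<1$, the set $\{z\in\Lambda\cap K:|F(z)-t|\le r\}$ can be covered by
$O(r^{-\beta-\epsilon})$ balls of radius $r$. The constant depends on $F$
only through the neighbourhood, its $C^2$ norm and a lower bound for
$|\nabla F|$.
\end{lem}

\begin{proof}
Let $M(r)$ be the least number of balls needed, and let $r=e^{-u}$ be
small. Consider a ball of radius $r$ that contains a point
$z_*\in\Lambda\cap K$ with $|F(z_*)-t|\le r^2$. By Taylor's formula, all
such points in this ball are within $O(r^2)$ of the great circle $C_w$
through $z_*$ orthogonal to $\nabla F(z_*)$. They are covered by balls
$B_\gamma$ with $\gamma\in\Gamma_{2u}\cap\cP_{2u}^A(w)$ and
$|z_\gamma-z_*|\lesssim r$, for a suitable $A$. Lemma \ref{lem:count} ii)
now gives $M(r^2)\lesssim r^{-\beta-\epsilon/2}M(r)$.

Apply this $k$ times, starting from the trivial bound
$M(r^{2^{-k}})\lesssim r^{-2^{1-k}}$. For $k$ large in terms of $\epsilon$
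we get $M(r)\lesssim r^{-\beta-\epsilon}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slice}]
A regular $C^2$ arc is locally a level set as in Lemma \ref{lem:curve}, so
the upper bound follows from Proposition \ref{prop:beta}. If $\delta>1$,
some line meets $\Lambda$ in dimension $\delta-1$, by Marstrand's slicing
theorem \cite{M}. If a non-elementary subgroup $\Delta$ preserves a circle
$C$, then its limit set lies in $\Lambda\cap C$ and has Hausdorff dimension
at least $\delta(\Delta)$ \cite{BJ}. Elementary subgroups of $\Gamma$ have
exponent 0. This gives the lower bound.
\end{proof}

\section{Projections along circles}

From now on $\tau<\delta-1$. By Lemma \ref{lem:count} iii) and Proposition
\ref{prop:beta} we have $\beta=\delta-1>\tau$, so $D=3$. Covering with the
balls $B_\gamma$, we also get, for every $B$ and uniformly in $w\in\cC_B$,
\begin{equation}\label{tube}
\mu\{z:|\la w,\xi(z)\ra|\le Be^{-v}\}\le e^{-\delta v+\beta v+o(v)}
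=e^{-v+o(v)}.
\end{equation}

Fix a smooth $\chi\ge0$ supported on $[-1,1]$ with integral 1, and put
$\psi(s)=\chi(s)-e^{-1}\chi(s/e)$. Then $\psi$ is supported on $[-3,3]$ and
has integral 0. For real $n\ge0$ define
\[
T_n(w;\phi,a)=e^n\int\phi(z)\,\psi\big(e^na(z)\la w,\xi(z)\ra\big)\,d\mu(z).
\]
Let $T_n^B(w)$ be the supremum of $|T_n(w;\phi,a)|$ over all functions
$\phi,a$ on $S^2$ such that $a\ge1/B$ and the supremum norms and Lipschitz
constants of $\phi$ and $a$ are at most $B$. By \eqref{tube},
$T_n^B\le e^{o(n)}$ on $\cC_B$. The main result of this section is that the
cancellation in $\psi$ gives an exponential gain for every circle.

\begin{prop}\label{prop:circle}
For every $B\ge1$ there is $c>0$ such that $T_n^B(w)\lesssim e^{-cn}$ for
all $n$ and all $w\in\cC_B$.
\end{prop}

We first prove this for most circles, by the usual Fourier proof of
Marstrand's theorem.

\begin{lem}\label{lem:most}
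There is $c_1>0$ such that, for every $B$ and all large $v$, the set
$\{w\in\cC_B:T_v^B(w)>e^{-c_1v}\}$ meets at most $e^{(9-c_1)v}$ cells of
scale $3v$.
\end{lem}

\begin{proof}
Fix $0<s<\min(1,\delta-1)$ and put $\kappa=s/10$. We use the coordinates
\eqref{coord} and absorb the factor $(1-b^2)^{-1/2}$ into $a$. Partition
$S^2$ into $O(e^{2\kappa v})$ Borel sets $U$ of diameter at most
$e^{-\kappa v}$. Choose an $e^{-\kappa v}$-dense set $\mathcal A$, with
$O(e^{\kappa v})$ elements, in the interval of possible values of $a$. On
each $U$ replace $\phi$ by a constant and $a$ by an element of
$\mathcal A$. By \eqref{tube},
\[
T_v^B(w)\lesssim e^{-\kappa v+o(v)}+W(\omega,b),
\]
where
\[
W(\omega,b)=\sum_U\sum_{a\in\mathcal A}
\Big|e^v\int_U\psi\big(e^va(\omega\cdot z-b)\big)\,d\mu(z)\Big| .
\]
Since $\hat\psi(0)=0$, we have $|\hat\psi(x)|^2\lesssim|x|^s$. Use
Plancherel's theorem in $b$, polar coordinates in $\R^3$, and the Fourier
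formula for energy \cite[Chapter 3]{Mt}. The square of the
$L^2(d\omega\,db)$ norm of each summand is then at most a constant times
\[
e^{-sv}\int_{\R^3}|\widehat{\mu|_U}(\zeta)|^2|\zeta|^{s-2}\,d\zeta
\lesssim e^{-sv}\iint\frac{d\mu(z)\,d\mu(z')}{|z-z'|^{1+s}}\lesssim e^{-sv}.
\]
Hence $\|W\|_2\lesssim e^{(3\kappa-s/2)v}=e^{-2\kappa v}$.

The function $W$ has Lipschitz constant $O(e^{(2+\kappa)v})$. If
$T_v^B(w)>e^{-\kappa v/2}$, it follows that $W\gtrsim e^{-\kappa v/2}$ on
the ball of radius $e^{-3v}$ about the coordinates of $w$. By Chebyshev's
inequality these balls have total measure $O(e^{-3\kappa v})$. We can take
$c_1=\kappa/2$.
\end{proof}

Next we describe how $T_n$ changes under magnification. For large $i$
choose a partition of unity $\{\phi_\gamma\}_{\gamma\in\Gamma_i}$ on
$\Lambda$, with $0\le\phi_\gamma\le1$, $\phi_\gamma$ supported in
$B_\gamma$, and Lipschitz constants $O(e^i)$. Writing $|\gamma'|$ for the
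spherical derivative, we have
\begin{equation}\label{conformal}
\la w,\xi(\gamma z)\ra=|\gamma'(z)|\la\gamma^{-1}w,\xi(z)\ra,\qquad
\int f\,d\mu=\int f(\gamma z)|\gamma'(z)|^\delta\,d\mu(z).
\end{equation}
Consequently
\begin{equation}\label{renorm}
T_n(w;\phi\phi_\gamma,a)
=e^{(1-\delta)i}\,T_{n-i}(\gamma^{-1}w;\tilde\phi,\tilde a),
\end{equation}
where
\[
\tilde\phi=((\phi\phi_\gamma)\circ\gamma)\,(e^i|\gamma'|)^\delta,\qquad
\tilde a=(a\circ\gamma)\,e^i|\gamma'| .
\]
The first identity in \eqref{conformal} is linear in $w$. Taking
$w=\gamma o$ and using \eqref{orbit}, we see that $|\gamma'|\asymp e^{-i}$
on $\gamma^{-1}B_\gamma$. Taking $w=o$, we see that $(e^i|\gamma'|)^{-1}$
is an affine function of $z$ with bounded coefficients. So if $(\phi,a)$ is
admissible for $T^B$, then $(\tilde\phi,\tilde a)$ is admissible for
$T^{B'}$, after $\tilde a$ is redefined outside $\gamma^{-1}B_\gamma$. Here
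$B'$ depends only on $B$ and $\Gamma$.

\begin{proof}[Proof of Proposition \ref{prop:circle}]
Choose $\eta$ with $D(\eta)>3-c_1/3$, and write $n=i+v$ with $3v=\eta i$.
Let $w\in\cC_B$. The left side of \eqref{renorm} vanishes unless $B_\gamma$
is within $O(e^{-n})$ of $C_w$, and in that case
$\gamma\in\cP_i^{B'}(w)$, after increasing $B'$. Summing over $\gamma$ we
get
\begin{equation}\label{sum}
T_n^B(w)\le e^{-\beta i}\sum_{\gamma\in\cP_i^{B'}(w)}T_v^{B'}(\gamma^{-1}w).
\end{equation}
Let $X_i(w)$ be the set of $\gamma$ in this sum for which
$T_v^{B'}(\gamma^{-1}w)>e^{-c_1v}$.

There is $\epsilon>0$ such that $\#X_i(w)\le e^{(\beta-\epsilon)i}$ for all
large $i$ and all $w\in\cC_B$. Indeed, otherwise some of these sets would
form a rich sequence. By Lemma \ref{lem:most}, its final states would meet
at most $e^{(3-c_1/3)\eta i}$ cells of scale $\eta i$, contrary to the
choice of $\eta$.

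The terms of \eqref{sum} with $\gamma\in X_i(w)$ therefore contribute at
most $e^{-\epsilon i+o(n)}$. By \eqref{beta}, the others contribute at most
$e^{-c_1v+o(n)}$.
\end{proof}

\section{General case}

Let $F$ and $\phi$ be as in Theorem \ref{thm:main}, transferred to the
sphere. As in \cite{PR}, we show that smooth approximations of the density
converge uniformly at an exponential rate. Put
\[
y_n(t)=e^n\int\phi(z)\,\chi\big(e^n(F(z)-t)\big)\,d\mu(z).
\]
The measures $y_n(t)\,dt$ converge weakly to $F_*(\phi\mu)$.

\begin{prop}\label{prop:gen}
There is $c_2>0$, depending only on $\Gamma$, such that
$\|y_n-y_{n-1}\|_\infty\lesssim e^{-c_2n}$.
\end{prop}

\begin{proof}
Fix $t$, let $n$ be large, and put $i=3n/4$. With the partition of unity of
the previous section,
\[
y_n(t)-y_{n-1}(t)=\sum_{\gamma\in\Gamma_i}
e^n\int\phi\,\phi_\gamma\,\psi\big(e^n(F-t)\big)\,d\mu .
\]
If the term of $\gamma$ is not zero, there is a point
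$z_*\in\Lambda\cap B_\gamma\cap\supp\phi$ with $|F(z_*)-t|\le3e^{-n}$. By
Lemma \ref{lem:curve} there are at most $e^{(\delta-1)i+o(n)}$ such terms.

In each of them we replace $\phi$ by $\phi(z_*)$, and $F-t$ by
\[
F(z_*)-t+\nabla F(z_*)\cdot z=\lambda\la w,\xi(z)\ra,
\qquad\la w,w\ra=1,\quad\lambda\asymp1 .
\]
As $\nabla F(z_*)\cdot z_*=0$, on $B_\gamma$ this changes $\phi$ by
$O(e^{-i})$ and $F-t$ by $O(e^{-2i})$. Since
$\mu(B_\gamma)\lesssim e^{-\delta i}$, the total error is at most
\[
e^{(\delta-1)i+o(n)}\cdot e^n\cdot e^{n-2i}\cdot e^{-\delta i}
=e^{-n/4+o(n)}.
\]

The modified term equals
$\phi(z_*)\lambda^{-1}T_{n+\log\lambda}(w;\phi_\gamma,1)$. For large $n$ we
have $|w|\le2$ and $|\la w,\xi(z_*)\ra|\le e^{-i}$. By \eqref{orbit},
$\gamma^{-1}w\in\cC_{B_0}$ for a constant $B_0$ depending only on $\Gamma$.
Enlarging $B_0$, we can also assume that the functions
$\tilde\phi,\tilde a$ which \eqref{renorm} produces from $\phi=a=1$ are
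admissible for $T^{B_0}$. By \eqref{renorm} and Proposition
\ref{prop:circle}, each modified term is $O(e^{(1-\delta)i}e^{-cn/4})$,
where $c$ corresponds to $B_0$. Their sum is at most $e^{-cn/4+o(n)}$.
\end{proof}

It follows that $y_n$ converges uniformly to a density $y$ of
$F_*(\phi\mu)$, with $\|y-y_n\|_\infty\lesssim e^{-c_2n}$. Clearly $y_n$
has Lipschitz constant $O(e^{2n})$, so for every $n$
\[
|y(t)-y(t')|\lesssim e^{-c_2n}+e^{2n}|t-t'| .
\]
Choosing $n$ to balance the two terms, we see that $y$ is H\"older
continuous with exponent $\alpha=c_2/(2+c_2)$.

For the projections $\pi_\theta$ all the constants above are uniform in
$\theta$, and $y_n$ has Lipschitz constant $O(e^{2n})$ in $\theta$ as well.
The same argument gives H\"older continuity in $(\theta,t)$, and Theorem
\ref{thm:main} is proved.

\end{document}
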